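\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\FZ}{\mathsf{FZ}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\gF}{\mathsf{g}_{\mathsf{FZ}}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Sv}{\mathsf{S}[\mathbf{v}]}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\DR}{DR}

\begin{document}
\baselineskip=16pt

\begin{center}
{\bf An asymptotic converse to the Faber-Zagier relations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{10pt}


\vspace{15pt}

In {\em Relations in the tautological ring} \cite{PP1}, Pandharipande and
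Pixton proved that the Faber-Zagier relations hold among the $\kappa$
classes of $\M_g$. These relations are conjectured to be complete. We prove
an asymptotic form of completeness with no restriction on the degree. Its
simplest case is the following.

\begin{quote}
{\em Fix $k$ and $\epsilon>0$. For large $g$, every relation among the
$\kappa$ classes of $\M_g$, in Chow or in cohomology, is a combination of
Faber-Zagier relations of genus $\lfloor(1-\epsilon)g\rfloor$ modulo
$\kappa_{k+1},\kappa_{k+2},\ldots$\,.}
\end{quote}

\noindent
We first restate completeness as a formula for the least genus in which a
stable homology class can be realized. The main step, Theorem 1, is an
integrality statement in the homology of the moduli spaces of stable curves.
Theorem 2 deduces an asymptotic version of the formula. As an application,
Theorem 3 shows that the top degree of the $\kappa$ ring of a surface with
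one boundary component is asymptotic to $2g/3$. The converse in its final
form is Theorem 4. The full conjecture is not proved here.

\vspace{15pt}
\noindent{\bf A. The genus of a stable homology class}
\vspace{10pt}

\noindent I. {\em The relations.}
\vspace{10pt}

All homology and cohomology is rational, and $\kappa_i$ has degree $i$. Let
$$A(t)=\sum_{i\geq0}\frac{(6i)!}{(3i)!(2i)!}\,t^i,\qquad
B(t)=\sum_{i\geq0}\frac{(6i)!}{(3i)!(2i)!}\,\frac{6i+1}{6i-1}\,t^i .$$
Put $\Psi_{3j}=t^jA$ and $\Psi_{3j+1}=t^jB$. With variables $p_i$ of weight
$i$, for positive $i\not\equiv2$ mod 3, write
$$\Psi=\Psi_0+\sum_i p_i\Psi_i
=(1-p_1)\exp\Big(-\sum_{i\geq1}x_i(\mathbf p)\,t^i\Big).$$
For $g\geq2$, let $\FZ_g\subset\Q[\kappa_1,\kappa_2,\ldots]$ be the span of
the coefficients
$$\Big[(1-p_1)^{2-2g}\exp\Big(\sum_{i\geq1}x_i(\mathbf p)\,\kappa_it^i\Big)
\Big]_{t^r\mathbf p^\sigma}$$
for which $3r-g-1-|\sigma|$ is even and nonnegative. Here $|\sigma|$ is the
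weight of $\mathbf p^\sigma$. By \cite[Theorem 5]{PP1}, the elements of
$\FZ_g$ vanish in the Chow ring of $\M_g$.

Conjecture 2 of \cite{PP2} asserts that there are no other relations. It
holds for $r\leq g/3$ by homological stability, for $r\geq g-2$ by
\cite{PPZ2}, and for $g\leq23$ by Faber's computations. Pixton proved it for
$g=25$ in {\em The tautological ring of $\M_{25}$ is not Gorenstein}
\cite{Pix}. Kong \cite[Section 4.2]{Kong} reports machine-generated proofs,
not yet independently checked, for $g\leq40$ and for $5r+1\leq2g$.

The closest predecessor of our method is Janda's {\em Frobenius manifolds
near the discriminant and relations in the tautological ring} \cite{Jan}.
There, the relations coming from a generically semisimple cohomological field
theory are shown to follow from the 3-spin relations of \cite{PPZ1}. We study
instead the universal theory, which has no finite rank and records all
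cohomological relations.

\vspace{10pt}
\noindent II. {\em Two genera.}
\vspace{10pt}

Let $\M_g^1$ be the moduli space of nonsingular curves with a {\em framed}
marking, that is, a marking with a nonzero tangent vector. It classifies
surfaces with one boundary component. The pair of pants product makes
$\bigoplus_gH_{2*}(\M_g^1)$ a commutative ring. Let $H$ be the class of a
point in genus 1. By the theorems of Harer and Madsen-Weiss \cite{MW}, the map
$$z\mapsto H^g\,\big\langle z,e^{x\kappa}\big\rangle,\qquad
e^{x\kappa}=\exp\Big(\sum_{i\geq1}x_i\kappa_i\Big),$$
identifies the localization of this ring at $H$ with
$\Q[H^{\pm1},x_1,x_2,\ldots]$. Thus a polynomial $f(x)$, with $\deg x_i=i$,
is both a stable homology class and a linear form on
$\Q[\kappa_1,\kappa_2,\ldots]$.

Let $\g(f)$ be the least $g$ for which $H^gf$ comes from $H_*(\M_g^1)$. Then
$$\g(f+f')\leq\max(\g(f),\g(f')),\qquad \g(ff')\leq\g(f)+\g(f').$$
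The stable range \cite{Bol} gives $\g(f)\leq3r$ for $f$ of degree $r$.

For a series $Z=Z(0)\exp(-\sum x_it^i)$, write $f(Z)$ for $f(x)$. If $f\neq0$
is homogeneous of degree $r$, define
$$\gF(f)=3r-\ord f(\Psi),$$
where $\ord$ is the least weight of a monomial $\mathbf p^\sigma$ which
occurs. For inhomogeneous $f$, take the maximum over the homogeneous parts.
Equivalently, $-\gF(f)$ is the order in $s$ of $f(\Psi(t/s^3,s^ip_i))$. So
$-\gF$ is a valuation.

\begin{Lemma}\label{lower}
For $f\neq0$ homogeneous of degree $r$, we have
$$\tfrac32\,r\leq\gF(f)\leq\g(f).$$
\end{Lemma}

\begin{proof}
The first inequality comes from Gauss's continued fraction. Let
$F(a,b)=\sum_i(a)_i(b)_i(432t)^i/i!$. Then
$$F(a,b+1)-F(a,b)=432\,a\,t\,F(a+1,b+1).$$
Start with $F_{-1}=F(\frac16,-\frac16)=\frac12(A-B)$ and
$F_0=F(\frac16,\frac56)=A$, and continue to raise the two arguments
alternately to define $F_1,F_2,\ldots$\,. Let $R_j=t^jF_j$. Up to nonzero
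factors, $R_1=A+B$ and $R_{j+1}=R_j-tR_{j-1}$ for $j\geq1$. Hence $R_j$ is a
combination of the $\Psi_i$ with $i\leq3j/2$.

Give $a_j$ weight $j$. Since $R_j=t^j+\cdots$, the polynomial
$f(A+\sum_{j\geq1}a_jR_j)$ is nonzero, and its terms have weight at most
$r$. It is obtained from $f(\Psi)$ by substituting for each $p_i$ a series
whose terms have weight at least $2i/3$. So $\ord f(\Psi)\leq3r/2$.

For the second inequality, assume $r>0$. Then $g=\g(f)\geq2$, and $f$
annihilates $\FZ_g$ and $\FZ_{g+1}$. If $\ord f(\Psi)<3r-g$, a lowest term of
$f(\Psi)$ gives a relation of genus $g$ or $g+1$, according to parity, which
$f$ does not annihilate.
\end{proof}

Completeness on $\M_g^1$ is the statement $\g=\gF$. To pass to $\M_g$, we
will use the following result, which bounds the effect of the parity
condition.

\begin{Lemma}\label{parity}
If $f\in\Q[x_1,\ldots,x_k]$ is homogeneous and annihilates $\FZ_g$, then
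$\gF(f)\leq g+3k+1$.
\end{Lemma}

\begin{proof}
Give $\Psi_0$ a variable coefficient $p_0$ of weight 0, so that
$\Psi=U(t)A+U'(t)B$ for generic series $U$ and $U'$. The function
$G=\Psi(0)^{2-2g}f(\Psi)$ is homogeneous of degree $2-2g$ in the first
coefficients $a_0,\ldots,a_k$ of $\Psi$. Let a bar denote the substitution
$p_i\mapsto(-1)^ip_i$. By hypothesis, one of $G\pm\overline G$ has order at
least $3r-g$, where $r=\deg f$.

We have $\overline\Psi(-t)=U(t)A(-t)-U'(t)B(-t)$. Since $A(0)=1$ and
$B(0)=-1$, the $a_j$ and $\overline a_j$ together form a basis of the span of
the $p_i$ with $i\leq3k+1$. In these coordinates, $\partial/\partial a_j$
annihilates $\overline G$ and lowers the order by at most $3k+1$. Hence
$(2-2g)G=\sum_ja_j\,\partial G/\partial a_j$ has order at least $3r-g-3k-1$.
\end{proof}

\vspace{5pt}
\noindent III. {\em Gaussian integrals.}
\vspace{10pt}

The series $A$ and $B$ are the asymptotic expansions of the Airy function and
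of its derivative, see \cite{BJP}. This gives $\gF$ an interpretation in terms
of Gaussian integrals.

\begin{Lemma}\label{airy}
Let $\Xi(\xi)=\exp\big(\sum_{l\geq-1}u^lS_l(\xi)\big)$, where the $S_l$ are
power series in one variable and $S_{-1}=O(\xi^3)$. Let
$$Z(u)=\exp\Big(\frac{su}{2}\frac{d^2}{d\xi^2}\Big)\,\Xi\,\Big|_{\xi=0}.$$
Then the polynomial $f(Z)$ has degree at most $\gF(f)$ in $s$.
\end{Lemma}

\begin{proof}
We may assume that $f$ is homogeneous of degree $r$, that the coefficients
are complex numbers, and that $S_{-1}'''(0)\neq0$. Put $\varepsilon=1/s$. Up
to normalization, $Z$ is the formal Gaussian integral of
$e^{-\varepsilon\xi^2/2u}\,\Xi$. By versality of the unfolding of a cubic
critical point, there is a coordinate $z\in\xi\,\C[[\xi,\varepsilon]]^\times$
in which
$$S_{-1}-\varepsilon\xi^2/2=W,\qquad W=z^3/3-cz^2,\qquad
c\in\varepsilon\,\C[[\varepsilon]]^\times .$$
Integration by parts reduces the integrand to $(U+(z-c)U')\,e^{W/u}dz$, with
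$U,U'\in\C[[u,c]]$ and $U(0,0)\neq0$. With a common normalization,
$$\int e^{W/u}dz=A(t),\qquad \int(z-c)\,e^{W/u}dz=c\,B(t),\qquad
t=\frac{u}{576\,c^3}.$$
So $Z$ is a multiple of $\Psi(t,\mathbf p)$ with $p_i=O(c^i)$. Therefore
$f(Z)=O(c^{-3r+\ord f(\Psi)})$.
\end{proof}

\vspace{10pt}
\noindent{\bf B. The universal field theory}
\vspace{10pt}

\noindent I. {\em Tensors.}
\vspace{10pt}

For a finite set $I$, let $\mathsf T(I)$ be the even homology of the moduli
space of possibly disconnected stable curves, of all genera, marked by $I$. We
also allow two kinds of formal components: bare edges joining two markings,
and bare circles. Disjoint union and gluing of markings obey the rules of
tensor product and contraction, with the bare edge $\eta=\langle\ ,\ \rangle$
as metric. We will therefore write elements of $\mathsf T(I)$ as multilinear
forms, and call them {\em vectors} when $|I|=1$. This is only notation: all
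formulas below are identities of homology classes.

Let $c_n=[\Mb_{0,n}]$. The tensor $c_3$ defines a commutative and associative
product $ab$ of vectors. Contracting the product with $\eta$ gives a vector
$E$, the class of a point of $\Mb_{1,1}$. We adjoin a vector $\beta$ subject
to
\begin{equation}\label{char}
\beta(ab)=\beta(a)\beta(b),\qquad\text{equivalently}\quad
a\beta=\beta(a)\,\beta ,
\end{equation}
where $\beta(a)=\langle\beta,a\rangle$. Concretely, the resulting space of
tensors is
$$\sS(I)=\mathsf T(I)\oplus\mathsf T(I\sqcup\{*\}).$$
The {\em root} $*$ carries $\beta$, and two roots are merged by attaching both
to a 3-pointed rational curve. The scalars form a commutative ring
$\sS=\sS(\emptyset)$. Let
$$\sS^\circ=\Q\oplus\bigoplus_{g\geq1}H_{2*}(\Mb_{g,1})\subset\sS .$$
Discarding curves with an unmarked connected component is a ring retraction
$\sS\to\sS^\circ$.

The maps $\M_g^1\to\Mb_{g,1}$ respect products. So we obtain elements
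$$H=\beta(E)=\langle\beta,\beta\rangle\in\sS^\circ,\qquad
x_i\in\sS^\circ[H^{-1}].$$
In the other direction, every tensor can be evaluated in the rank 1 theory
with classes $H^{g-1+n/2}e^{x\kappa}$ on $\Mb_{g,n}$ and with $\beta=H^{1/2}$.
This evaluation $\ev$ respects products and contractions. It is the identity
on $\Q[H^{\pm1},x]$.

The letters $a,b,\xi,v,v_1,v_2,\ldots$ denote {\em generic vectors}. These
are labels for markings, and markings with the same label are unordered. With
countably many labels we obtain a commutative ring $\Sv$. Tensors are
identified with its multilinear elements, and they may have coefficients
involving further labels. From now on we invert $H$. A scalar or tensor is
{\em regular} if it can be written without inverting $H$. Products and
contractions of regular tensors are regular.

\vspace{10pt}
\noindent II. {\em Restriction to the boundary.}
\vspace{10pt}

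Let $\rho=v\otimes v$, and let $\iota$ be the gluing map from curves with two
additional ordered markings. For $z\in\mathsf T(I)$, define
$$\dd z=\sum_{j\in I}(\psi_j\cap z)(\ldots,\rho\,a_j,\ldots)
-\frac12\,(\iota^*z)(\ldots,v,v),$$
and put $\dd\eta=0$. This is Givental's infinitesimal action \cite{Giv} in
lowest order. The normal bundle of a node has class $-\psi-\psi'$, so the
excess intersection formula shows that $\dd$ is a derivation which commutes
with contractions. Since $\dd c_3=0$, we may set $\dd\beta=0$.

As in \cite{Pix}, we will produce cycles on the open moduli space from cycles
whose restrictions to the boundary vanish.

\begin{Lemma}\label{open}
Classes from $\M_g^1$ are annihilated by $\dd$. Conversely, if $z\in\sS$ and
$\dd z=0$ before $H$ is inverted, then the projection of $z$ to $\sS^\circ$
comes from $\bigoplus_gH_*(\M_g^1)$.
\end{Lemma}

\begin{proof}
The first claim is clear. For the second, let $z^\circ$ be the projection.
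Then $\dd z^\circ$ consists of those terms of $\dd z$ which have no unmarked
component and have a label $v$ on the component of the root. So
$\dd z^\circ=0$. The terms of $\dd z^\circ$ have distinct topological types.
Hence $\psi\cap z^\circ$ and all boundary restrictions of $z^\circ$ vanish.

By the Gysin sequence of $\M_g^1\to\M_{g,1}$, strictness of weights, and
\cite[Corollaire 8.2.8]{Del}, the kernel of $H^*(\Mb_{g,1})\to H^*(\M_g^1)$
is spanned by multiples of $\psi$ and push-forwards under $\iota$. The class
$z^\circ$ annihilates this kernel.
\end{proof}

In particular, an element of $\sS^\circ[H^{-1}]$ which is annihilated by
$\dd$ lies in $\Q[H^{\pm1},x]$ and equals its evaluation.

Here is an example which we will need. Let
$$\Gamma(a,b)=c_4(\beta,\beta,a,b),\qquad
w_j=c_{j+3}(\beta,\ldots,\beta,\cdot\,),\qquad K_j=\beta(w_j),$$
and let $\langle\beta\rangle_1=[\Mb_{1,1}]\in\sS^\circ$. From the definition
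and \eqref{char},
\begin{gather*}
\dd K_1=H^2\rho(\beta,\beta),\qquad
\dd\tr\Gamma=2H\rho(\beta,\beta)-H\rho(\beta,E),\\
\dd\langle\beta\rangle_1=\tfrac1{24}\rho(\beta,E)-\tfrac12\rho(\beta,\beta).
\end{gather*}
The three evaluations are $H^3x_1$, $H^2x_1$ and $Hx_1/24$. Therefore
\begin{equation}\label{x1}
12H^3x_1=10K_1+H\tr\Gamma+24H^2\langle\beta\rangle_1 .
\end{equation}

\vspace{10pt}
\noindent III. {\em Shifts.}
\vspace{10pt}

Let $\nabla_a$ be pull-back to the universal curve, with the label $a$ on the
new marking, and put $\nabla_a\eta=0$. The $\nabla_a$ are commuting
derivations of $\mathsf T$ which commute with contractions, and
$\nabla c_n=c_{n+1}$. Applying $\nabla_v$ to associativity gives
\begin{equation}\label{wdvv}
\Gamma(v,ab)+H\,c_4(\beta,v,a,b)=\beta(a)\Gamma(v,b)+\beta(b)\Gamma(v,a).
\end{equation}
So $\nabla_v$ extends to a derivation $\partial_v$ compatible with
\eqref{char}, by
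$$\partial_v\beta=P(v,\cdot\,),\qquad P=\Gamma/H .$$
Differentiating $\beta\beta=H\beta$ shows that a derivation of $\mathsf T$
has at most one such extension. Hence the $\partial_v$ commute.

The derivations $\partial_v$ have poles, but
$$D_{a,b}=\partial_{ab}-\beta(a)\,\partial_b-\beta(b)\,\partial_a$$
preserves regularity, since $D_{a,b}\,\beta=-c_4(\beta,a,b,\cdot\,)$ by
\eqref{wdvv}. Contracting $a,b$ with a regular 2-tensor $Q$ gives a derivation
$D_Q$ of $\Sv[H^{-1}]$. We call the $D_Q$ {\em regular derivations}. We have
\begin{equation}\label{Ds}
D_QH=-2\,\Gamma(Q),\qquad H\partial_v=-D_{\beta,v},\qquad
\partial_E=D_\eta+2\,\partial_\beta .
\end{equation}

\vspace{10pt}
\noindent IV. {\em The differential equation.}
\vspace{10pt}

Consider the series
$$Z(u)=H^{-1/2}\exp\Big(-\sum_{i\geq1}x_i(-u)^i\Big),$$
where the square root is a formal symbol. It satisfies the quantum
differential equation. The proof adapts Teleman's argument in {\em The
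structure of 2D semi-simple field theories} \cite{Tel}.

\begin{Proposition}\label{qde}
$\big(u\partial_a+\beta(a)\big)\big(u\partial_b+\beta(b)\big)Z
=\big(u\partial_{ab}+\beta(ab)\big)Z$.
\end{Proposition}

\begin{proof}
Let $\M_{g,n}^m$ parametrize nonsingular curves with $m$ framed and $n$
ordinary markings. In degrees which are small compared with $g$, its
cohomology is freely generated by the $\kappa_i$, pulled back from $\M_g$,
and the $n$ cotangent classes \cite{Loo,MW}. We work throughout in such
degrees.

Let $\Omega_g$ be the tensor-valued cohomology class whose value on a cycle
is that cycle. On $\M_g^1$ we have $\Omega_g(\beta)=H^ge^{x\kappa}$. If two
curves are glued to a pair of pants at framed markings carrying $\beta$, their
classes $\Omega$ multiply. Glue $\M_{g_1}^1$ to $\M^1_{g_2,1}$ and set the
$\kappa$ classes of the second factor to zero. We find
$$\Omega_g(\beta,a)=H^ge^{x\kappa}J(a,\psi)\quad\text{on }\M_{g,1}^1,$$
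where $J(a,\psi)=\sum_iJ_i(a)\psi^i$ is independent of $g$ and $J_0=\beta$.
Further gluing shows that each additional marking contributes a factor $J$,
with $\psi=0$ if the marking is framed.

Let $\pi:\mathcal C\to\M^2_{g,1}$ be the universal curve, with framed
sections $\Delta_1,\Delta_2$ and ordinary section $\Delta$. Put
$\mathsf e=H^{g+1}e^{x\kappa}$. The complement of the sections is
$\M^2_{g,2}$, so on $\mathcal C$ we have
$$\Omega_g(\beta,\beta,b,a)=\mathsf e\,J(b,\psi)\,J(a,c_1(\omega_\pi))
+\gamma\Delta+\gamma_1\Delta_1+\gamma_2\Delta_2 .$$
The coefficients come from the base. They are unique, because restriction to
the complement is surjective and the Gysin sequence splits. Restriction to
$\Delta$ gives
$$\psi\gamma=\mathsf e\,\big(J(a)J(b)-J(ab)\big),$$
where the argument $\psi$ is omitted.

To find $\gamma_2$, glue $\M^1_{g-g_0,1}$, carrying $b$, to the first framed
marking of the universal curve over $\M^2_{g_0}$, with that section removed.
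Here $g_0$ is large and fixed. Compare the coefficients of $\Delta_2$ in
degree 0 on $\M^2_{g_0}$. This shows that $\gamma_2$ is $\mathsf eJ(b)$ times
a scalar which depends only on $a$. By symmetry the same holds for $\gamma_1$.

Now use
$$\partial_a\big(\Omega_g(\beta,\beta,b)\big)
=\pi_*\Omega_g(\beta,\beta,b,a)+\Omega_g(\partial_a\beta,\beta,b)
+\Omega_g(\beta,\partial_a\beta,b)$$
and divide by $\mathsf e$. For a scalar $c(a)$ independent of $g$, we obtain
\begin{multline*}
\partial_aJ(b)+J(b)\Big((g+1)\,\partial_a\log H
+\sum_{i\geq1}\kappa_i\,\partial_ax_i\Big)\\
=J(b)\Big(c(a)+\sum_{i\geq0}\kappa_iJ_{i+1}(a)\Big)
+\frac{J(a)J(b)-J(ab)}{\psi},
\end{multline*}
where $\kappa_0=2g-2$. The coefficients of $g$ and of $\kappa_i$ give
$$\partial_a\log H=2J_1(a),\qquad \partial_ax_i=J_{i+1}(a).$$
In other words, $J(a,-u)=\beta(a)+u\,\partial_a\log Z$. What remains is
$$\partial_aJ(b)=c'(a)J(b)+\big(J(a)J(b)-J(ab)\big)/\psi$$
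for a scalar $c'(a)$. At $\psi=0$ and $b=\beta$, this reads
$HJ_1(a)=Hc'(a)+HJ_1(a)$. So $c'(a)=0$, and setting $\psi=-u$ gives the
Proposition.
\end{proof}

\vspace{5pt}
\noindent V. {\em Poles.}
\vspace{10pt}

Repeated differentiation usually increases the order of a pole without bound.
The Faber-Zagier condition prevents this.

\begin{Proposition}\label{poles}
Let $f$ be homogeneous with $\gF(f)\leq g$, and let $\phi=H^gf$. There is an
integer $M$ such that $H^MD_1\cdots D_n\phi$ is regular for all $n\geq0$ and
all regular derivations $D_i$. Moreover, for every regular derivation $D$ and
every $j$, the product of $\phi$ with some power of $D^jH$ is regular.
\end{Proposition}

\begin{proof}
The second claim follows from the first. Indeed, the regular elements whose
products with all the $D_1\cdots D_n\phi$ are regular form an ideal, which is
stable under $D$ and contains $H^M$. In characteristic 0 its radical is also
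stable under $D$. We prove the first claim in three steps.

\vspace{5pt}
\noindent{\em Step 1. A generating function for the derivatives.} Let
$$\Phi(\xi)=\exp\Big(\frac1u\sum_{n\geq2}\frac1{n!}\,
\partial_\xi^{\,n-1}\beta(\xi)\Big)\cdot e^{\partial_\xi}Z .$$
Let $y(a)$ be $u$ times the derivative with respect to $\xi$ in the direction
$a$. Then $u\,\partial_a\Phi=(y(a)-P(a,\xi))\Phi$. Apply $e^{\partial_\xi}$ to
Proposition \ref{qde} and use \eqref{wdvv}. With
$m_n=c_{n+3}(a,b,\xi,\ldots,\xi,\cdot\,)/n!$, the result is
\begin{equation}\label{DPhi}
u\,D_{a,b}\Phi=\big(y(a)y(b)+L\big)\Phi,\qquad
L=-\sum_{n\geq1}y(m_n)-\sum_{n\geq2}\beta(m_n),
\end{equation}
where $\xi$ stands to the left of $y$ in $L$.

Give $\xi$ and $y$ order 1, and give $u$ order 2. All terms of $u\log\Phi$
and of $L$ have order at least 2. Let $\omega$ be the general linear
combination, with indeterminate coefficients, of the monomials of order at
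least 2 in $u,y(v_1),y(v_2),\ldots$\,. Then $(e^{\omega/u}\Phi)(0)$ is a power
series in $u$. Let $\phi_\omega$ be the value of $\phi$ when this series is
used in place of $Z$ to define $H$ and the $x_i$. We view $\phi_\omega$ as a
formal series in the coefficients of $\omega$.

Conjugation by $e^{\omega/u}$ replaces $\xi$ by
$\xi+\partial\omega/\partial y$. Make this replacement in $L$, move $\xi$ to
the left, and set $\xi=0$. The result $\omega'$ has order at least 2, has
regular coefficients, and vanishes for $\omega=0$. By \eqref{DPhi},
\begin{equation}\label{Domega}
D_{a,b}\,\phi_\omega=\frac{d}{d\tau}\,
\phi_{\omega+\tau(y(a)y(b)+\omega')}\Big|_{\tau=0}.
\end{equation}
By induction, $D_1\cdots D_n\phi$ is a sum of contractions of Taylor
coefficients of $\phi_\omega$ with regular tensors. So it suffices to bound
the poles of these coefficients.

Each coefficient involves only finitely many vectors $v_1,\ldots,v_N$. We may
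then take $\xi=\sum\xi_iv_i$ and work with ordinary power series in $N$
variables, provided that our bound does not depend on $N$. Regard $P$ as the
matrix $P(v_i,v_j)$, and write
$$\omega=\omega_0u+\tfrac12Q(y,y)+\omega_{\geq3}.$$
The first term only multiplies $\phi_\omega$ by $e^{-2g\omega_0}$, and we omit
it.

By the expansion in connected Feynman diagrams,
$$e^{\omega_{\geq3}/u}\,\Phi=H^{-1/2}e^{P(\xi,\xi)/2u}\,\Xi(\xi),$$
where $u\log\Xi$ is a power series in $\xi,u$ of order at least 3. Completing
the square gives
\begin{equation}\label{gauss}
\phi_\omega=\big(H\det(1-QP)\big)^g\,F(G),\qquad G=(1-QP)^{-1}Q .
\end{equation}
Here $F(G)=\pm f\big((e^{G(y,y)/2u}\,\Xi)(0)\big)$ is a polynomial in the
symmetric matrix $G$. Only terms of $\Xi$ of total order $2\deg f$ contribute.
So the coefficients of $F$ have poles of order bounded independently of $N$.

\vspace{5pt}
\noindent{\em Step 2. Every minor of $P$ has at most a simple pole.} Take
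$\phi=H$. Then $\phi_\omega=H\det(1-QP)$ does not involve $\omega_{\geq3}$.
Since $\omega'$ vanishes for $\omega=0$, equation \eqref{Domega} shows by
induction on the degree in $Q$ that all Taylor coefficients are regular. The
coefficients of $\det(1-QP)$ span a $GL_N$-stable space containing the
principal minors. The minors of a given size of a symmetric matrix span an
irreducible representation, so this space contains all minors.

\vspace{5pt}
\noindent{\em Step 3. The bound.} The series $e^{G(y,y)/2u}\,\Xi$ has the
same form as $\Xi$. Apply Lemma \ref{airy} to its restriction to the line
spanned by $\ell\in\Q^N$. We see that $F(G+s\,\ell\otimes\ell)$ has degree at
most $g$ in $s$.

The polynomials with this property form a $GL_N$-stable subspace of the ring
of functions on symmetric matrices. That ring is multiplicity free, and its
highest weight vectors are the monomials in the leading principal minors
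\cite[Section 5.7]{GW}. The degree of such a monomial in $G_{11}$ is its
number of factors. Hence $F$ is a combination of products of $g$ minors of
$G$, the empty minor being allowed. The coefficients are rational linear
combinations of those of $F$.

The product of $\det(1-QP)$ with a minor of $G$ is, up to sign, a maximal
minor of
$$\big(1-QP\ \big|\ Q\big)=\big(1\ \big|\ Q\big)
\begin{pmatrix}1&0\\-P&1\end{pmatrix}.$$
By Cauchy-Binet it is linear in the minors of $P$. By Step 2 it becomes
regular after multiplication by $H$. So the poles of \eqref{gauss} are no
worse than those of the coefficients of $F$.
\end{proof}

\vspace{5pt}
\noindent VI. {\em Double ramification cycles.}
\vspace{10pt}

We also need a formula for $x_n$ which can be estimated.

\begin{Proposition}\label{path}
There are regular vectors $\theta_0,\theta_1,\ldots$, with $\theta_0$ a
rational multiple of $E$, which have the following property. Let
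$\theta=\sum\theta_jq^j$, and define an operator $T=\sum T_nq^n$ by $T_0=1$
and $dT/dq=T\circ\partial_\theta$. Then
$$\big[T\big(\beta(\theta)\big)\big]_{q^n}=H^{n+1}Y_n(x),$$
where $Y_n\in\Q[x]$ is homogeneous of degree $n$. For $n\geq1$, the
coefficient of $x_n$ in $Y_n$ is nonzero.
\end{Proposition}

\begin{proof}
Let
$$X=\sum_{g\geq1}q^g\,\lambda_g\cap\DR_g(1,-1),$$
viewed as a symmetric endomorphism. A prime denotes $d/dq$. Let
$X_a=c_3(a,\cdot\,,\cdot\,)+\nabla_aX$. This is the corresponding series for
$\DR_g(1,-1,0)$, with $g\geq0$.

We multiply the splitting formulas of {\em Integrals of $\psi$-classes over
double ramification cycles} \cite[Theorems 4 and 5]{BSSZ} by $\lambda_g$.
Only the terms with a single edge survive, and we obtain
\begin{gather*}
(\psi_1X)'=XX',\qquad(\psi_2X)'=X'X,\qquad\psi_1X_a=XX_a,\\
(2q\tfrac d{dq}+1)\,\psi_1X_a=2q\,X_aX'+X\,(2q\tfrac d{dq}+1)X_a .
\end{gather*}
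The last two equations give $[X_a,X']=0$. This is an instance of the
commutativity of Buryak's hierarchy \cite{Bur}.

Next we use the unfolding argument of Hertling and Manin \cite{HM}. Let
$$C(\xi,q)=\sum_{n\geq1}\frac1{n!}\,c_{n+2}(\xi,\ldots,\xi,\cdot\,,\cdot\,)
+e^{\nabla_\xi}X,$$
and let $C_a=e^{\nabla_\xi}X_a$ be its derivative in the direction $a$. We
have $[C_a,C']=0$. Hence
$$[C_a,C_b]'=[C',C_b]_a-[C',C_a]_b=0 .$$
Since $[C_a,C_b]$ vanishes at $q=0$ by associativity, all first derivatives
of $C$ commute.

For a connected cycle $U$, viewed as an endomorphism, let $U\mathbf1$ be the
push-forward which forgets the input marking. We put
$c_3(a,\cdot\,,\cdot\,)\mathbf1=a$. Then $(U_1U_2)\mathbf1=U_1(U_2\mathbf1)$,
and $C\mathbf1=\xi+O(q)$. Take $(C\mathbf1,q)$ as new variables. The first
derivatives of $C$ still commute, and in the new variables
$$C'a=C'C_a\mathbf1=C_aC'\mathbf1=0 .$$
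So $C(\xi,q)=C(C\mathbf1,0)$. At $\xi=0$ we find $X=C(\xi(q),0)$, where
$\xi(q)=X\mathbf1$.

Let $T$ be $e^{\partial_\xi}$ followed by the substitution $\xi=\xi(q)$. It
respects products and contractions. Define $\theta$, with coefficients in
$\mathsf T$, by $T\theta=\xi'(q)$. Then $T'=T\circ\partial_\theta$, and
$\theta_0$ is a 0-cycle on $\Mb_{1,1}$. We have shown that $X'$ is the image
under $T$ of multiplication by $\theta$. By \eqref{char},
\begin{equation}\label{eigen}
X'\,(T\beta)=Y\cdot T\beta,\qquad
Y=T\big(\beta(\theta)\big)\in\sS^\circ[H^{-1}][[q]].
\end{equation}

On curves of compact type, the double ramification cycle restricts to a
product of double ramification cycles on each boundary divisor. Also
$\DR_g(0)=\pm\lambda_g$ and $\lambda_g^2=0$. So only divisors separating the
two markings contribute to $\dd X$, and
$$\dd X=\rho\,(\psi_1X)+(\psi_2X)\,\rho-X\rho X,\qquad
\dd X'=[\rho X-X\rho,\ X'].$$
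Apply $\dd$ to \eqref{eigen} and pair with $T\beta$. Since $X'$ is symmetric
and $\langle T\beta,T\beta\rangle=H+O(q)$ is invertible, $\dd Y=0$.

By Lemma \ref{open}, $Y=\ev Y$. Evaluating \eqref{eigen} gives
$\ev Y=\ev X'$. Hence
$$Y_{g-1}=g\int_{\DR_g(1,-1)}\lambda_g\,e^{x\kappa},$$
which has degree $g-1$. The coefficient of $x_{g-1}$ is
$g\int_{\DR_g(1,-1,0)}\lambda_g\psi_3^g$. The double ramification hierarchy of
the trivial theory is KdV \cite{Bur}, and this integral is the coefficient of
the highest derivative in the $g$-th KdV flow, up to normalization. So it is
nonzero.
\end{proof}

\vspace{10pt}
\noindent{\bf C. Integrality}
\vspace{10pt}

\noindent I. {\em Seminorms.}
\vspace{10pt}

Completeness on $\M_g^1$ would imply that $H^gf$ is regular whenever
$\gF(f)\leq g$. We prove that it is as close as we like to being integral.

\begin{Theorem}\label{integral}
Let $f$ be homogeneous with $\gF(f)\leq g$, and let $\phi=H^gf$. For every
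$N\geq1$, the element $H\phi^N$ of $\sS[H^{-1}]$ is integral over $\sS$.
\end{Theorem}

The proof occupies the rest of Section C. For a ring $R$ containing $H$, a
{\em point} of $R[H^{-1}]$ will mean a multiplicative ultrametric seminorm
which is at most 1 on $R$.

\begin{Lemma}\label{val}
If $z\in R[H^{-1}]$ satisfies $|z|\leq1$ at every point, then $Hz^N$ is
integral over $R$ for every $N$.
\end{Lemma}

\begin{proof}
We use the valuative criterion. Let $\nu$ be a valuation of $R[H^{-1}]$, of
any rank, which is nonnegative on $R$. If $\nu(H)=0$, then $\nu(z)\geq0$.
Otherwise let
$$\overline\nu(z')=\sup\{\,m/n\ :\ n>0,\ n\nu(z')\geq m\nu(H)\,\}
\in(-\infty,\infty].$$
Then $2^{-\overline\nu}$ is a point. So $\overline\nu(z)\geq0$, which gives
$N\nu(z)\geq-\nu(H)$.
\end{proof}

A point of $\sS[H^{-1}]$ extends to $\Sv[H^{-1}]$ by setting the generic
vectors to zero. So it suffices to prove $|\phi|\leq1$ at every point of
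$\Sv[H^{-1}]$. Suppose this is false.

If $|\phi|>1$, then $|H|<1$, and a power of the seminorm has $|H|=h$, where
we fix $h=1/2$. The points with $|H|=h$ form a compact set. Let $h^{-\alpha}$
be the maximum of $|\phi|$ on this set. Then $\alpha>0$, and
\begin{equation}\label{extreme}
|\phi|\,|H|^\alpha\leq1
\end{equation}
at every point. Let $\X$ be the nonempty set of points with $|H|=h$ and
$|\phi|=h^{-\alpha}$. Define
$$\|z\|=\sup_{\X}|z| .$$
The norm of a tensor is defined by inserting distinct new generic vectors.
Regular tensors have norm at most 1. We will show $\|\phi\|\leq1$, which is a
contradiction.

\begin{Lemma}\label{insert}
For a tensor $U$ and a vector $w$, we have $\|U(w,\ldots)\|\leq\|U\|\,\|w\|$.
\end{Lemma}

\begin{proof}
A point of $\X$ is given by a homomorphism from $\Sv[H^{-1}]$ to a complete
algebraically closed valued field $\K$, with valuation ring $\mathcal O$.
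Choose $c\in\K$ with $|c|>\|w\|$. Adjoin one more generic vector $v$ to $\Sv$,
and let $R$ be the base change of the resulting ring to $\mathcal O$.

Every point of $R[H^{-1}]$ with $|H|=h$ extends the norm of $\K$. After
renaming the labels, it therefore gives a point of $\X$. So Lemma \ref{val}
applies to $z=\langle w,v\rangle/c$. Consequently, for each $N$ there is an
$M$ with $H^{M+n}z^{nN}$ in the image of $R$ for all $n$.

Let $U'(v)$ be regular and homogeneous of degree $j$ in $v$. Contract
$z^{jnN}$ with $(U')^{nN}$ along the markings labelled $v$. We obtain
$$h^{M+jn}\,|U'(w/c)|^{nN}\leq1 .$$
Letting first $n$ and then $N$ tend to infinity gives $|U'(w/c)|\leq1$. So
the substitution $v=w/c$ defines a point of $\X$. Hence
$|U(w,\ldots)|\leq|c|\,\|U\|$, and $|c|$ can be taken arbitrarily close to
$\|w\|$.
\end{proof}

\vspace{5pt}
\noindent II. {\em The maximum principle.}
\vspace{10pt}

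\begin{Lemma}\label{flow}
Let $D$ be a regular derivation and let $s>0$. Suppose $\|D^nz\|\leq s^n$ for
all regular $z$ and all $n$. Then $\|Dz\|\leq s\|z\|$ for all
$z\in\Sv[H^{-1}]$.
\end{Lemma}

\begin{proof}
Fix a point of $\X$, with field $\K$ as above. Let $z(\tau)\in\K[[\tau]]$ be
the image of $e^{\tau D}z$. For regular $z$, this series converges on the
disc $|\tau|<1/s$. So $\phi(\tau)$ is meromorphic on the disc.

Since $H(0)\neq0$, at any given point of the disc some derivative
$(D^jH)(\tau)$ is nonzero. By Proposition \ref{poles}, $\phi(\tau)$ has no
pole there. So $\phi(\tau)$ converges on the disc.

For $s_0>s$, the Gauss norm of radius $1/s_0$ defines a new point of
$\Sv[H^{-1}]$. On regular elements and on $\phi$ it is
$\max_n|D^nz|\,s_0^{-n}$. Thus neither $|H|$ nor $|\phi|$ decreases. By
\eqref{extreme}, neither increases, and the new point lies in $\X$. Hence
$|Dz|\leq s_0\|z\|$ for regular $z$. Let $s_0$ tend to $s$. The general case
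follows from the quotient rule, since $|H|=h$ on all of $\X$.
\end{proof}

The hypothesis always holds with $s=1$. So regular derivations do not
increase norms. By \eqref{Ds},
\begin{equation}\label{Gam}
\|\Gamma(Q)\|\leq h
\end{equation}
for every regular $Q$. In particular, $\Gamma$, $\tr\Gamma$, $w_1$ and $K_1$
have norm at most $h$.

\begin{Lemma}\label{getz}
$\|K_2\|\leq h$.
\end{Lemma}

\begin{proof}
Getzler's relation \cite{Get} in $H_4(\Mb_{1,4})$ is
$$12\delta_{2,2}-4\delta_{2,3}-2\delta_{2,4}+6\delta_{3,4}
+\delta_{0,3}+\delta_{0,4}-2\delta_\beta=0$$
in his notation. Insert $\beta$ at all four markings. The stratum
$\delta_{0,4}$ gives a nonzero multiple of $c_5(\beta,\beta,\beta,\beta,E)$.
Each of the other six strata has a rational component with at most four
special points, at least two of which are markings. It therefore gives a
regular multiple of $H$ or a term $\Gamma(Q)$ with $Q$ regular. Hence
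$\|c_5(\beta,\beta,\beta,\beta,E)\|\leq h$. By \eqref{Ds},
$$D_\eta K_1=c_5(\beta,\beta,\beta,\beta,E)-2K_2
+4\,\Gamma(\beta,D_\eta\beta).$$
All terms other than $2K_2$ have norm at most $h$.
\end{proof}

\vspace{5pt}
\noindent III. {\em The shift along $\beta$.}
\vspace{10pt}

The regular derivation $\delta=H\partial_\beta=-D_{\beta,\beta}$ satisfies a
better estimate.

\begin{Proposition}\label{half}
$\|\delta z\|\leq h^{1/2}\|z\|$ for all $z$.
\end{Proposition}

\begin{proof}
Since $\delta\beta=w_1$, we have
\begin{equation}\label{ode}
\begin{aligned}
\delta H&=2K_1,&\qquad
\delta K_1&=HK_2+4\langle w_1,w_1\rangle,\\
\delta w_1&=Hw_2+3\,\Gamma(w_1,\cdot\,),&
\delta K_2&=HK_3+5\langle w_2,w_1\rangle .
\end{aligned}
\end{equation}
For any regular tensor $U$, there are regular tensors $U'$ and $U''$ with
\begin{equation}\label{ode2}
\delta U=HU'+U''(w_1,\ldots).
\end{equation}

Let $s\leq1$ be the least number such that $\|\delta^nz\|\leq s^n$ for all
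regular $z$ and all $n$. By Lemma \ref{flow}, it suffices to show
$s\leq h^{1/2}$. Suppose $s>h^{1/2}$. Lemma \ref{flow} bounds the norms of
$\delta H$, $\delta w_1$ and $\delta K_2$ by $sh$. Then \eqref{ode} and Lemma
\ref{insert} give, in turn,
$$\|K_1\|\leq sh,\qquad\|w_2\|\leq s,\qquad\|K_3\|\leq s .$$

Since $h<s^2$, we can choose $s_1<s$ so that $\mu=s/s_1$ satisfies
$\mu^3h\leq s_1^2$. Assign numbers $m(U)$ as follows.
$$\begin{array}{c|ccccccc}
U&H&K_1&K_2&w_1&w_2,\ K_3&\Gamma&\text{any regular tensor}\\ \hline
m(U)&\mu h&sh&s_1^2&\mu^2h&s&s_1&1
\end{array}$$
We claim that $\|\delta^nU\|\leq m(U)\,s_1^n$ in every column. For $n=0$,
this follows from \eqref{Gam}, Lemma \ref{getz}, and the three bounds above.

By the Leibniz rule and Lemma \ref{insert}, the inductive step reduces to the
following check: in each term of $\delta U$, the product of the numbers $m$
is at most $s_1m(U)$. For the first four columns we use \eqref{ode}:
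\begin{align*}
H&:& sh&= s_1\cdot\mu h,\\
K_1&:& \max(\mu hs_1^2,\ \mu^4h^2)&\leq s_1\cdot sh,\\
K_2&:& \max(\mu hs,\ \mu^2hs)&\leq s_1\cdot s_1^2,\\
w_1&:& \max(\mu hs,\ \mu^2hs_1)&= s_1\cdot\mu^2h .
\end{align*}
For the last three columns we use \eqref{ode2}. There $m(U)\geq s_1$, and the
products are at most $\mu^2h\leq s_1^2$. This proves the claim. Its last
column contradicts the minimality of $s$.
\end{proof}

\vspace{5pt}
\noindent IV. {\em Proof of Theorem \ref{integral}.}
\vspace{10pt}

Proposition \ref{half} gives $\|K_1\|\leq h^{3/2}$. By \eqref{x1} and
\eqref{Gam},
$$\|x_1\|\leq h^{-3/2}.$$

By \eqref{Ds}, the operator $\partial_w$ has norm at most $h^{-1}$ for every
regular vector $w$. The operator $\partial_E=D_\eta+2\delta/H$ has norm at
most $h^{-1/2}$. In the notation of Proposition \ref{path}, the norm of
$\partial_{\theta_j}$ is therefore at most $h^{-(j+1)/2}$. Hence the norm of
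$T_n$ is at most $h^{-n/2}$.

We also have $\|\beta(\theta_j)\|\leq h^{1-j/2}$. For $j=0$, this holds
because $\beta(E)=H$. For $j\geq2$, it holds because $\theta_j$ is regular.
For $j=1$, it follows from the bound on $x_1$ and the equation
$$\beta(\theta_1)=H^2Y_1-T_1\big(\beta(\theta_0)\big).$$

Proposition \ref{path} now gives $\|H^{n+1}Y_n\|\leq h^{1-n/2}$, so
$\|Y_n\|\leq h^{-3n/2}$. Since $x_n$ occurs in $Y_n$, induction yields
$$\|x_n\|\leq h^{-3n/2}$$
for all $n$. If $f$ has degree $r$, then $g\geq3r/2$ by Lemma \ref{lower}.
Thus $\|\phi\|\leq h^{g-3r/2}\leq1$, which contradicts
$\|\phi\|=h^{-\alpha}$. \qed

\vspace{15pt}
\noindent{\bf D. The converse}
\vspace{10pt}

\noindent I. {\em Products.}
\vspace{10pt}

\begin{Proposition}\label{products}
Let $f_1,\ldots,f_n$ be homogeneous with $\gF(f_i)\leq m$, and let
$\epsilon>0$. There is a constant $C$ such that every product $f$ of $l$ of
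the $f_i$, with repetitions allowed, satisfies $\g(f)\leq(m+\epsilon)l+C$.
\end{Proposition}

\begin{proof}
Choose $N\geq1/\epsilon$, and let $\phi_i=H(H^mf_i)^N$. By Theorem
\ref{integral}, there is a finitely generated subalgebra $R\subset\sS$
containing $H$ such that the $\phi_i$ lie in $R[H^{-1}]$ and are integral over
$R$. So a fixed power $H^{C_1}$ multiplies every monomial $\phi$ in the
$\phi_i$ into the image of $R$.

Let $z\in R$ represent $H^{C_1}\phi$. Since $\dd$ annihilates
$\Q[H^{\pm1},x]$, the element $\dd z\in\Sv$ is killed by a power of $H$. It
lies in the $R$-module generated by $\dd R$, which is finitely generated
because $\dd$ is a derivation. Since $R$ is Noetherian, a fixed power
$H^{C_2}$ kills all the $H$-torsion of this module. Hence $\dd(H^{C_2}z)=0$.

By Lemma \ref{open} and evaluation, $H^{C_1+C_2}\phi$ comes from
$\bigoplus_gH_*(\M_g^1)$. This proves the bound when every $f_i$ occurs with
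multiplicity divisible by $N$. The remaining factors, fewer than $nN$ in
number, only change $C$.
\end{proof}

\vspace{5pt}
\noindent II. {\em The asymptotic genus.}
\vspace{10pt}

\begin{Theorem}\label{genus}
Fix $k\geq1$ and $\epsilon>0$. There is a constant $C$ such that
$$\gF(f)\leq\g(f)\leq(1+\epsilon)\,\gF(f)+C$$
for all nonzero $f\in\Q[x_1,\ldots,x_k]$. More generally, if
$f\in\Q[x_1,x_2,\ldots]$ has weighted degree at most $n$ in the variables
$x_{k+1},x_{k+2},\ldots$, then
$$\g(f)\leq(1+\epsilon)\big(\gF(f)+3n\big)+C .$$
\end{Theorem}

\begin{proof}
The lower bound is Lemma \ref{lower}. For the upper bound, we reduce to
products by the method of Demailly, Ein and Lazarsfeld \cite{DEL}.

Let $V_m$ be the space of $f\in\Q[x_1,\ldots,x_k]$ with $\gF(f)\leq m$. By
Lemma \ref{lower}, its elements have ordinary degree at most $m$. So the
$V_m\subset H^0(\mathbb P^k,\mathcal O(m))$ form a graded linear series. Let
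$\mathfrak b_m$ be the base ideals, and let
$\mathcal J_m=\mathcal J(\mathfrak b_{mp}^{1/p})$, for $p$ sufficiently
divisible, be the asymptotic multiplier ideals. We use three facts.

\begin{enumerate}
\item[(i)] $\mathfrak b_{ml}\subset\mathcal J_m^l$, by subadditivity
\cite[Sections 11.1 and 11.2]{Laz}.
\item[(ii)] $\mathcal J_m(m)$ is globally generated. Indeed, Nadel vanishing
gives $H^i(\mathcal J_m(m-i))=0$ for $i>0$, so the sheaf is 0-regular.
\item[(iii)] $H^0(\mathcal J_m(m))\subset V_{m+c}$ for an integer $c$
independent of $m$.
\end{enumerate}
To see (iii), recall that $\nu=-\gF$ is the restriction of the order in $s$
on $\Q(s,p_1,\ldots,p_{3k+1})$. A nontrivial restriction of a divisorial
valuation is divisorial. Let $c$ bound its log discrepancy on $\mathbb P^k$.
By the definition of a multiplier ideal, a section $f$ of $\mathcal J_m(m)$
satisfies
$$\nu(f)\geq\tfrac1p\min\nu(V_{mp})-c\geq-m-c .$$

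Fix $m\geq(c+1)/\epsilon$. By (ii), $\mathcal J_m(m)$ determines a line
bundle on the blow-up of $\mathcal J_m$ which is generated by
$H^0(\mathcal J_m(m))$. So $\bigoplus_lH^0(\mathcal J_m^l(ml))$ is a finite
module over the subring generated in degree 1.

By (i) and (iii), every $f\in V_{ml}$ is therefore a linear combination of
products of at most $l$ elements of a homogeneous basis of $V_{m+c}$, each
multiplied by a polynomial from a fixed finite set. Proposition
\ref{products} gives $\g(f)\leq(m+c+1)l+C$. Taking
$l=\lceil\gF(f)/m\rceil$ proves the first statement.

For the second statement, note that $\gF(\partial f/\partial x_j)\leq\gF(f)$.
Indeed, with $p_0=1$, the vector field $\sum_ip_i\,\partial/\partial p_{i+3j}$
sends $\Psi$ to $t^j\Psi$ and lowers weights by $3j$. Write
$f=\sum_\alpha x^\alpha f_\alpha$, where $x^\alpha$ is a monomial of degree
$|\alpha|\leq n$ in $x_{k+1},x_{k+2},\ldots$ and
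$f_\alpha\in\Q[x_1,\ldots,x_k]$. Taylor's formula
$$f_\alpha=\sum_{\alpha'}\frac{(-x)^{\alpha'}}{\alpha!\,\alpha'!}\,
\frac{\partial^{\alpha+\alpha'}f}{\partial x^{\alpha+\alpha'}}$$
gives $\gF(f_\alpha)\leq\gF(f)+3(n-|\alpha|)$. Now apply the first statement
to $f_\alpha$, and use $\g(x^\alpha)\leq3|\alpha|$.
\end{proof}

In particular, $\lim_{N\to\infty}\g(f^N)/N=\gF(f)$ for every nonzero stable
homology class $f$.

\begin{Theorem}\label{top}
The subring of $H^*(\M_g^1)$ generated by the $\kappa$ classes vanishes in
degrees $r>2g/3$. For each $\epsilon>0$ and all large $g$, it is nonzero in
every degree $r\leq(2/3-\epsilon)g$.
\end{Theorem}

\begin{proof}
The vanishing is Lemma \ref{lower}. The logarithm of the number of partitions
of $r$ is asymptotic to $\pi\sqrt{2r/3}$. The logarithm of the number of
monomials $\mathbf p^\sigma$ with $|\sigma|\leq n$ is asymptotic to
$\pi\sqrt{4n/9}$, see \cite[Chapter 6]{And}. So for any $\epsilon'>0$ and
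large $r_0$, a dimension count gives a nonzero $f$ of degree $r_0$ with
$$\ord f(\Psi)\geq(3/2-\epsilon')\,r_0,\qquad\text{that is,}\quad
\gF(f)\leq(3/2+\epsilon')\,r_0 .$$
Apply Theorem \ref{genus}, with $k=r_0$, to the classes $f^Nx_1^j$ with
$0\leq j<r_0$.
\end{proof}

Thus, in every degree $r\leq(2/3-\epsilon)g$, some $\kappa$ monomial on
$\M_{g,1}$ is not divisible by $\psi$, in Chow or in cohomology.

\vspace{10pt}
\noindent III. {\em Relations on $\M_g$.}
\vspace{10pt}

Let $\mathsf I_g$ be the kernel of
$\Q[\kappa_1,\kappa_2,\ldots]\to H^*(\M_g)$. It contains the ideal of
relations in Chow, which contains $\FZ_g$. Let $\mathsf K_{k,n}$ be the ideal
generated by the monomials in $\kappa_{k+1},\kappa_{k+2},\ldots$ of degree
greater than $n$. For example,
$\mathsf K_{k,0}=(\kappa_{k+1},\kappa_{k+2},\ldots)$.

\begin{Theorem}\label{main}
Fix $k\geq1$ and $\epsilon>0$. For all sufficiently large $g$, the inclusions
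$$\FZ_g\ \subset\ \mathsf I_g\ \subset\ \FZ_{g'}+\mathsf K_{k,n}$$
hold in every degree, whenever $g'\geq2$, $n\geq0$ and
$g'+6n\leq(1-\epsilon)g$.
\end{Theorem}

\begin{proof}
The first inclusion is \cite[Theorem 5]{PP1}. For the second, let $f$ be
homogeneous and annihilate $\FZ_{g'}+\mathsf K_{k,n}$. We must show that $f$
annihilates $\mathsf I_g$.

The polynomial $f$ has weighted degree at most $n$ in
$x_{k+1},x_{k+2},\ldots$\,. In particular, it involves only the $x_i$ with
$i\leq k+n$. By Lemma \ref{parity},
$$\gF(f)\leq g'+3n+3k+1 .$$
By Theorem \ref{genus},
$$\g(f)\leq(1+\epsilon)(g'+6n+3k+1)+C,$$
which is at most $g$ when $g$ is large. So $f$ is represented by a cycle on
$\M_g^1$, and hence by a cycle on $\M_g$.
\end{proof}

\vspace{5pt}
\noindent IV. {\em Remarks.}
\vspace{10pt}

The classes in the proof of Theorem \ref{top} involve a bounded number of
variables. So, for suitable $k$, Theorem \ref{main} detects nonzero classes in
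degrees as close to $2g/3$ as we like, well above the middle degree of
$R^*(\M_g)$. Theorem \ref{genus} allows one to decide, up to a small relative
error in the genus, whether a given linear form in finitely many $\kappa$
classes is represented by a cycle.

The conjecture of \cite{PP2} would follow from Theorem \ref{main} with $g'=g$
and without $\mathsf K_{k,n}$. We do not prove this. Seminorms detect only
integral closure, so they give information about high powers of a class and
not about the class itself. The passage from powers to all polynomials uses a
fixed number of variables. The constants in Section D come from Noetherian
arguments and are not effective.

\begin{thebibliography}{99}

\bibitem{And} G. Andrews, {\em The theory of partitions}, Addison-Wesley,
1976.

\bibitem{Bol} S. Boldsen, {\em Improved homological stability for the mapping
class group with integral or twisted coefficients}, Math. Z. {\bf 270}
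(2012), 297--329.

\bibitem{Bur} A. Buryak, {\em Double ramification cycles and integrable
hierarchies}, Comm. Math. Phys. {\bf 336} (2015), 1085--1107.

\bibitem{BJP} A. Buryak, F. Janda, and R. Pandharipande, {\em The
hypergeometric functions of the Faber-Zagier and Pixton relations},
arXiv:1502.05150.

\bibitem{BSSZ} A. Buryak, S. Shadrin, L. Spitz, and D. Zvonkine, {\em
Integrals of $\psi$-classes over double ramification cycles}, Amer. J. Math.
{\bf 137} (2015), 699--737.

\bibitem{Del} P. Deligne, {\em Th\'eorie de Hodge III}, Publ. Math. IH\'ES
{\bf 44} (1974), 5--77.

\bibitem{DEL} J.-P. Demailly, L. Ein, and R. Lazarsfeld, {\em A subadditivity
property of multiplier ideals}, Michigan Math. J. {\bf 48} (2000), 137--156.

\bibitem{Get} E. Getzler, {\em Intersection theory on $\Mb_{1,4}$ and elliptic
Gromov-Witten invariants}, J. Amer. Math. Soc. {\bf 10} (1997), 973--998.

\bibitem{Giv} A. Givental, {\em Gromov-Witten invariants and quantization of
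quadratic Hamiltonians}, Mosc. Math. J. {\bf 1} (2001), 551--568.

\bibitem{GW} R. Goodman and N. Wallach, {\em Symmetry, representations, and
invariants}, Springer, 2009.

\bibitem{HM} C. Hertling and Yu. Manin, {\em Unfoldings of meromorphic
connections and a construction of Frobenius manifolds}, in Frobenius
manifolds, Vieweg, 2004, 113--144.

\bibitem{Jan} F. Janda, {\em Frobenius manifolds near the discriminant and
relations in the tautological ring}, arXiv:1505.03419.

\bibitem{Kong} B. Kong, {\em A candidate for a new tautological relation on
$\Mb_{4,27}$ in Chow}, arXiv:2612.25496.

\bibitem{Laz} R. Lazarsfeld, {\em Positivity in algebraic geometry II},
Springer, 2004.

\bibitem{Loo} E. Looijenga, {\em Stable cohomology of the mapping class group
with symplectic coefficients and of the universal Abel-Jacobi map}, J.
Algebraic Geom. {\bf 5} (1996), 135--150.

\bibitem{MW} I. Madsen and M. Weiss, {\em The stable moduli space of Riemann
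surfaces: Mumford's conjecture}, Ann. of Math. {\bf 165} (2007), 843--941.

\bibitem{PP1} R. Pandharipande and A. Pixton, {\em Relations in the
tautological ring}, arXiv:1101.2236.

\bibitem{PP2} R. Pandharipande and A. Pixton, {\em Relations in the
tautological ring of the moduli space of curves}, arXiv:1301.4561.

\bibitem{PPZ1} R. Pandharipande, A. Pixton, and D. Zvonkine, {\em Relations on
$\Mb_{g,n}$ via 3-spin structures}, J. Amer. Math. Soc. {\bf 28} (2015),
279--309.

\bibitem{PPZ2} R. Pandharipande, A. Pixton, and D. Zvonkine, {\em Tautological
relations via $r$-spin structures}, J. Algebraic Geom. {\bf 28} (2019),
439--496.

\bibitem{Pix} A. Pixton, {\em The tautological ring of $\M_{25}$ is not
Gorenstein}, arXiv:2609.15949.

\bibitem{Tel} C. Teleman, {\em The structure of 2D semi-simple field
theories}, Invent. Math. {\bf 188} (2012), 525--588.

\end{thebibliography}
\end{document}
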